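# Non-dense circles for the Apollonian group form a set of dimension zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a geometrically finite Kleinian group whose limit set is a circle packing, possibly with tangencies, such as the Apollonian gasket. We prove that, outside a set of Hausdorff dimension zero, every circle separating the limit set has a dense orbit. Consequently a geodesic plane through the interior of the convex core is dense or has closure of dimension exactly 2. We also show that a non-dense orbit closure is countable unless it contains an ideal polygon.

## 1. Introduction

Throughout, Γ < G = PSL₂(ℂ) is geometrically finite, its limit set Λ is not contained in a circle, and S²∖Λ is non-empty with all components round discs. Equivalently, the convex core of M = Γ∖ℍ³ has non-empty interior and non-empty totally geodesic boundary. The main example is the Apollonian group.

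Let $\mathcal C$ be the 3-manifold of circles and $\mathcal C_\Lambda$ the set of circles meeting Λ. Write $\Gamma^C$ for the stabilizer of C. A circle C is:

- *separating* if both components of S²∖C meet Λ, that is, its plane meets the interior of the convex core;
- *dense* if $\overline{\Gamma C}=\mathcal C_\Lambda$;
- *elementary* if it is separating, ΓC is closed and C∩Λ is countable;
- an *ideal polygon* if it is separating and C∩Λ is finite.

### Previous results

For lattices, every orbit of a circle is closed or dense (Ratner [Ra], Shah [Sh]). McMullen, Mohammadi and Oh extended this to separating circles for convex cocompact acylindrical manifolds [MMO1, MMO2]. Benoist and Oh [BO] treated geometrically finite manifolds with acylindrical compact core. Their result covers all packings with disjoint closed discs; see the survey [Oh]. They also proved that a separating circle has a discrete or dense orbit if C∩Λ contains a uniformly perfect Cantor set.

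These proofs need thick recurrence of the horocycle flow, which fails in the presence of tangencies (Khalil [Kh]). They do not cover the Apollonian group. Zhang [Z] classified the elementary circles of that group and showed that they are not isolated. He conjectured that a non-dense invariant set accumulates only on elementary circles, and left open whether each single plane is closed or dense. Plane closures can be fractal in quasifuchsian manifolds [MMO1]. I know of no earlier result excluding closures of fractional dimension in the Apollonian orbifold.

### New results

**Theorem A.** *The separating circles that are not dense form a countable union of sets of upper box dimension zero. In particular they form a set of Hausdorff dimension zero.*

*Hence a geodesic plane meeting the interior of the convex core is dense in M or has closure of Hausdorff dimension 2.*

This stands to the closed-or-dense problem as the theorem of Einsiedler, Katok and Lindenstrauss [EKL] stands to Littlewood's problem.

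**Theorem B.** *A separating circle with $\dim_H(C\cap\Lambda)>0$ is dense or has a non-elementary stabilizer.*

For the Apollonian group, a non-elementary stabilizer forces a closed orbit [Z, proof of Prop. 2.4]. So every separating circle meeting the gasket in positive dimension has a closed or dense orbit.

**Theorem C.** *Let $X_0\subset\mathcal C$ be closed and Γ-invariant, and suppose it contains neither $\mathcal C_\Lambda$ nor an ideal polygon. Then every separating circle of $X_0$ is elementary, or has non-elementary stabilizer and is isolated in $X_0$. There are only countably many such circles.*

So the behaviour conjectured by Zhang holds away from ideal polygons. In his Apollonian chains $M_A^{(n)}$ with n ≥ 4, every elementary circle has parabolic stabilizer [Z, App. B]. Theorem C and (P4) below then show that every separating circle has a closed or dense orbit.

I do not prove this full dichotomy for the Apollonian group itself. Any counterexample lies in a zero-dimensional set, meets the gasket in dimension zero, and accumulates on an ideal polygon.

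### Method

Section 3 replaces thick recurrence by recurrence in measure. It combines the polynomial drift of Margulis and Ratner with a change-of-scale device from Lindenstrauss's low entropy method [Li].

The two main new ideas follow. First, a non-dense plane with elementary stabilizer contains rays that spend almost all their time in cusps, and the first half of each excursion predicts the position of the plane. This gives an entropy inequality h ≤ h/2 (§4). That a cusp carries half the entropy is familiar from [ELMV]. Second, the angle between a circle and the packing is almost conserved across deep cusps. So two different angles force a bounded geodesic ray between them (§5).

## 2. Preliminaries

Passing to a finite-index subgroup, we assume Γ is torsion-free. A *disc* always means a component of S²∖Λ. We use the following standard facts.

- The discs fall into finitely many orbits, and each has a lattice as stabilizer.
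- The tangency points of discs are exactly the rank one parabolic points.
- There is an invariant family of horoballs $h_p$ at the parabolic points, at mutual distance at least 2, such that $\mathrm{hull}(\Lambda)\setminus\bigcup h_p$ is compact modulo Γ.
- A point deep in $h_p$ is far from hull(∂B) for every disc B with p ∉ ∂B.

We write $\mathcal N(E,r)$ for the least number of balls of radius r covering E.

**Charts.** For a frame x = Γg, "in the chart x" means after applying g⁻¹. The base point of x is (0,1) ∈ ℂ×ℝ₊, and its circle is $\hat{\mathbb R}$. Put
$$n_z(w)=w+z,\qquad a_t(w)=e^{-t}w,\qquad v_c(w)=\frac{w}{1+cw},$$
and $N=\{n_z\}$, $N^-=\{v_c\}$, $U=\{n_r:r\in\mathbb R\}$. The frame $xn_za_t$ is based at $(z,e^{-t})$.

A circle near $\hat{\mathbb R}$ has an equation $\operatorname{Im}w=q_2|w|^2+q_1\operatorname{Re}w+q_0$. Its *polynomial* is $Q(r)=q_2r^2+q_1r+q_0$. For real r, its polynomial in the chart $xn_ra_t$ is
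$$e^tQ(r+e^{-t}\,\cdot\,).\tag{1}$$

**Quoted results.** We use the arXiv numbering of [BO].

- **(P1)** If a family of circles covers a non-empty open subset of Λ, one of them is dense [MMO1, Cor. 4.2; BO, Prop. 3.1].
- **(P2)** Let $C_k\to D$ with $C_k\ne D$. Suppose that D is separating with non-elementary stabilizer, or that D = ∂B for a disc B and $C_k\not\subset\bar B$. Then the closure of $\bigcup\Gamma C_k$ contains $\mathcal C_\Lambda$ [BO, 3.3–3.5].
- **(P3)** A circle contained in Λ has a lattice as stabilizer [BO, Thm. 1.5].
- **(P4)** If C is separating and not dense, then every separating circle in $\overline{\Gamma C}$ that is preserved by a parabolic element of Γ lies in ΓC [BO, Prop. 4.2].

**Standing notation.** Fix a closed Γ-invariant set $X_0\not\supset\mathcal C_\Lambda$. Let **X** be the set of its separating circles with elementary stabilizer. Let $\mathcal X\subset\Gamma\backslash G$ be the set of frames whose circle lies in X.

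An *arc* of C ∈ X is a non-empty set I = C∩B, with B a disc. Its endpoints are *crossing points*, and $\sigma_I$ is the geodesic joining them. Its *angle* is the angle in (0,π/2] between C and ∂B.

**Lemma 1.**

(a) *A limit of separating circles of $X_0$ is separating. The set X is closed, and the other separating circles of $X_0$ are isolated in $X_0$. All angles of circles in X are at least some θ₀ > 0.*

(b) *For C ∈ X, the set C∩Λ is nowhere dense in C, and C has at least three arcs.*

(c) *X contains no regular C¹ curve.*

(d) *For compact $W\subset\mathcal X$ there is K ≥ 1 such that, in every chart x ∈ W, the line ℝ has a crossing point ζ with 1/K ≤ |ζ| ≤ K, on a disc of diameter at least 1/K.*

*Proof.* (a) Suppose separating circles $C_k\in X_0$ cross discs at angles tending to 0. Every geodesic on a finite-area surface meets a fixed compact set. So after translating we may assume that the disc is a fixed B and that the two crossing points have distinct limits. Then $C_k\to\partial B$, contradicting (P2). This gives θ₀.

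A non-separating limit of separating circles meets Λ and lies in some $\bar B$. It therefore equals ∂B or is internally tangent to it. The first case contradicts (P2), and the second forces angles tending to 0. The remaining assertions follow from (P2).

(b) An open interval in C∩Λ would contain a conical point. Magnifying there gives a circle of X inside Λ, contrary to (P3). So the arcs are dense in C. A single arc would make C non-separating. Exactly two arcs would give two discs touching at two points.

(c) Let $Q_\tau$ be such a curve, with $Q_0=0$, in a chart where three crossing points are finite. The non-zero polynomial $\dot Q_0$ does not vanish at one of them. The circles then cover a neighbourhood of that point, contrary to (P1).

(d) Some crossing point differs from 0 and ∞, and crossing a given disc is an open condition. Now use compactness. ∎

Call a frame with circle C ∈ X *admissible* if ∞ ∈ Λ and no parabolic element of $\Gamma^C$ fixes a point of ℝ. Such frames exist because $\Gamma^C$ is elementary.

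**Lemma 2.** *Let x be admissible and J ⊂ ℝ a compact interval. There are a compact $W\subset\mathcal X$ and c > 0 such that, for all distinct ξ, ξ′ ∈ J∩Λ:*

(a) *$xn_\xi a_{-\log|\xi-\xi'|}\in W$;*

(b) *some arc between ξ and ξ′ has length at least c|ξ−ξ′|.*

*Proof.* The point $z=((\xi+\xi')/2,\,|\xi-\xi'|)$ lies in the ideal triangle (ξ,ξ′,∞), at a fixed positive distance from its sides. So it lies in hull(Λ), at a definite distance from every $\sigma_I$.

If (a) fails, a sequence of such points $z_k$ goes arbitrarily deep into horoballs $h_{p_k}$. Their heights are bounded, so $p_k\neq\infty$, and no parabolic element of $\Gamma^C$ fixes $p_k$. Pass to a subsequence, move all $p_k$ to one point by Γ, and take a new chart with this point at ∞. The images $C_k$ of C are lines or have radii tending to infinity.

Suppose the cusp has rank two. Then X contains a line of irrational direction with respect to the cusp lattice. Indeed, if some $C_k$ is a line, it is such a line. Otherwise, translate the point of $C_k$ with a fixed irrational tangent direction into a fundamental domain, and take a limit. It follows that X contains all parallel lines, contrary to Lemma 1(c).

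Suppose the cusp has rank one. Then Λ lies in the strip between two half-plane discs. Since $C_k$ is not a line parallel to the strip, it crosses one of these discs for large k, at angle at least θ₀. The point $z_k$ lies over the strip at a height tending to infinity. So its distance to the corresponding $\sigma_I$ tends to 0, a contradiction.

Part (b) follows from (a), Lemma 1(b) and compactness. ∎

Call C ∈ X *tame* if its arcs have at most two different angles, and *wild* otherwise. The next proof adapts [Z, Lemma 2.3].

**Lemma 3.** *If C is tame, every convergent sequence in ΓC is eventually constant, and every accumulation point of C∩Λ is a limit point of $\Gamma^C$. So C is elementary. There are countably many tame circles.*

*Proof.* Represent circles by unit spacelike vectors in $\mathbb R^{3,1}$, so that angles are given by inner products. The vectors of three disjoint discs are linearly independent. Prescribing inner products with them defines an affine line. This line is not contained in the unit quadric, since its direction would then be a null vector representing a point on all three boundaries. So only finitely many circles make prescribed angles with three given discs.

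If $\gamma_kC\to C'$, then C′ crosses three discs, and so does $\gamma_kC$ for large k. The sequence is therefore eventually constant. In particular, each conical point on C is a limit point of $\Gamma^C$.

By Lemma 2(a), an accumulation point of C∩Λ is conical or is a parabolic fixed point of $\Gamma^C$. Hence there are at most two. So C∩Λ is countable and has at least three isolated points. These are tangency points of discs, which leaves countably many possibilities for C. ∎

## 3. No recurrence along horocycles

Let μ be an $a_1$-invariant probability measure on Γ∖G, and let L be U, N or N⁻. Call μ *L-recurrent* if every conull Borel set contains a pair x, xl with l ∈ L∖{e}. We use the standard theory of leafwise measures $\mu_x^L$ [EL, §§6–7].

- **(E1)** These are Radon measures on L, defined up to scale, with the identity in their support. They are equivariant under $a_1$ and unchanged on passing to ergodic components. For a conull set $\mathcal E$ and almost every x, we have $xl\in\mathcal E$ for $\mu_x^L$-almost every l. They are almost surely Dirac masses exactly when μ is not L-recurrent. If μ is ergodic and L-recurrent, they are almost surely non-atomic.
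- **(E2)** For ergodic μ, the dimension of $\mu_x^N$ is the entropy $h_\mu(a_1)$. Positive entropy, N-recurrence and N⁻-recurrence are equivalent [EL, Thm. 7.6].
- **(E3)** The maximal operator for $\mu_x^U$-averages over the intervals [−T,T] is of weak type (1,1) (Lindenstrauss–Rudolph [Li, Appendix]).

**Proposition 4.** *No $a_1$-invariant probability measure on $\mathcal X$ is U-recurrent.*

*Proof.* Suppose μ is one. By (E1) we may take it ergodic. Put $Y(x)=\overline{xU}\subset\mathcal X$. This is a Borel map into the space of closed sets with the Chabauty topology.

**Good sets.** Inside any conull set we can find a compact W on which Y is continuous, a set W′ ⊂ W with μ(W′) > 0.99, and κ > 0, with the following property.

> **(R)** If b ∈ ℤ and $y,\,ya_{-b}\in W'$, then there are σ₁, σ₂ ∈ [−1,1] with |σ₁|, |σ₂|, |σ₁−σ₂| ≥ κ and $yn_{\sigma_ie^b}\in W$.

To see this, choose κ so that, off a set of measure 0.001, each subinterval of [−1,1] of length at most 2κ has at most a quarter of the $\mu_y^U$-mass of [−1,1]. By Lusin's theorem and (E3), choose W so that, off another set of measure 0.001, we have y ∈ W and
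$$\mu^U_y\{|r|\le T:\ yn_r\notin W\}\le\tfrac14\,\mu^U_y[-T,T]\quad\text{for all }T>0.$$
Let W′ be the set of y with both properties. By equivariance, the choice of σ₁ and then σ₂ in (R) excludes at most three quarters of the mass.

Call x *generic* if its forward and backward $a_1$-orbits visit W′ with frequency μ(W′).

Continuity of Y on W has the following consequence.

> **(∗)** Let $x_k,x_k'\in W$ have the same limit, and let $y_k\in x_kU\cap W$ converge to y. Then every limit of points of $x_k'U$ lies in Y(y).

Indeed, $\lim Y(x_k')=\lim Y(x_k)=\lim Y(y_k)=Y(y)$. Below we pass to subsequences freely.

**Step 1.** Let $\mathcal G$ be the set of y such that $ya_\tau\in Y(y)$ for all τ ≥ 0, or for all τ ≤ 0. We claim that this invariant Borel set is conull.

Otherwise it is null, and we choose W disjoint from it. Since μ is N-recurrent, it is N⁻-recurrent by (E2). So there are generic points x and $x'=xv_c$ with c ≠ 0. By (E1) we may also assume that $xn_r$ is generic for some arbitrarily small r ≠ 0. Note that $x'a_t=xa_tv_{c_t}$, where $c_t=ce^{-t}$.

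*Case c ∉ ℝ.* Fix j ≥ 0. There are arbitrarily large b such that, with t = 2b−j, the points $xa_b$, $xa_t$ and $x'a_t$ all lie in W′. By (R), $xa_tn_r\in W$ for some $r=\sigma e^{t-b}$ with κ ≤ |σ| ≤ 1.

As b → ∞ we have $xa_tn_r\to y\in W$, $c_tr\to0$ and $c_tr^2\to z$. Here $z=ce^{-j}\sigma_\infty^2$ with κ ≤ |σ_∞| ≤ 1. Therefore
$$n_{-r}v_{c_t}n_r(w)=\frac{w-c_tr(w+r)}{1+c_t(w+r)}\longrightarrow w-z .$$
So $x'a_tn_r\to yn_{-z}$, and (∗) gives $yn_{-z}\in Y(y)$. Hence $Y(y)n_{-z}\subset Y(y)$.

In the chart y, the set X thus contains all the lines $\operatorname{Im}w=-k\operatorname{Im}z$ with k ≥ 0. Letting j → ∞, we obtain a chart in which X contains a half-plane of parallel lines. This contradicts Lemma 1(c).

*Case c ∈ ℝ.* Take a small r ≠ 0 with $xn_r$ generic, and put r′ = r/(1−cr). Then $v_cn_{r'}=n_ra_\tau v_{c'}$ for some c′, where $e^{-\tau}=(1-cr)^2$.

Let t → ∞ through times at which $xa_t$, $x'a_t$ and $xn_ra_t$ lie in W, with $xn_ra_t\to y$. Then $x'n_{r'}a_t\to ya_\tau$. By (∗), $ya_\tau\in Y(y)$, so $ya_{k\tau}\in Y(y)$ for all k ≥ 0. Now let r → 0, so that τ → 0 with τ ≠ 0. Continuity of Y gives a point of $W\cap\mathcal G$, a contradiction.

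**Step 2.** Almost every x has a circle that is not isolated in X.

Otherwise, by ergodicity, μ lives on the frames of a single orbit ΓC. Apply Poincaré recurrence in $\Gamma^C\backslash\mathrm{Stab}_G(C)$. For almost every frame, both 0 and ∞ are limit points of the stabilizer of its circle. There are at most two such limit points, so μ is not U-recurrent.

**Step 3.** Now choose $W\subset\mathcal G$. It suffices to find $y\in\mathcal G$ and a real s ≠ 0 with $yn_{is}\in\mathcal X$. For then $Y(y)n_{is}\subset\mathcal X$, so
$$ya_\tau n_{is}a_{-\tau}=yn_{ise^{-\tau}}\in\mathcal X$$
for all τ in a half-line. This contradicts Lemma 1(c).

Take a generic $x\in\mathcal G$ and circles of X whose polynomials Q in the chart x are non-zero and tend to 0. If one Q is constant, take y = x. Otherwise put, for each Q,
$$m(b)=\max(|q_2|e^{2b},\,|q_1|e^b),\qquad t(b)=\lfloor\log m(b)\rfloor .$$
Let R be the least integer with m(R) ≥ 1. Then R → ∞ as Q → 0.

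On the integers of [R, 3R/2], the function t is injective, 0 ≤ t(b) ≤ R+2, and b−t(b) ≥ R/2−2. By genericity, for large R one of these b has $xa_{-b}\in W'$ and $xa_{-t}\in W'$, where t = t(b). By (R), the frames
$$y_i=xa_{-t}n_{\sigma_ie^{b-t}}\qquad(i=1,2)$$
lie in W.

Put $P(\sigma)=e^{-t}Q(e^b\sigma)$. Its constant term tends to 0, and the larger modulus of its other two coefficients lies in [1,e). So P converges to a non-zero polynomial $P_\infty$ of degree at most 2 with $P_\infty(0)=0$. The limits of σ₁ and σ₂ are distinct and non-zero, so $P_\infty$ takes a value s ≠ 0 at one of them.

By (1), our circle has polynomial $P(\sigma_i+e^{t-b}\,\cdot\,)$ in the corresponding chart $y_i$. This tends to the constant s. So $y=\lim y_i\in W$ satisfies $yn_{is}\in\mathcal X$. ∎

We need a finite form of this result. Let $W\subset\mathcal X$ be compact and K ≥ 1. A *(W,K)-tree of depth m and height n* consists of a frame x and, for each ω ∈ {0,1}^m, a point $z_\omega$ with $|\operatorname{Im}z_\omega|\le e^{-n}$ and integers $0\le t_1(\omega)<\dots<t_m(\omega)\le n$. We require that:

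- $t_i(\omega)$ depends only on $\omega_1,\dots,\omega_{i-1}$;
- $xn_{z_\omega}a_{t_i(\omega)}\in W$ for all i and ω;
- $K^{-1}\le e^{t_i(\omega)}|z_\omega-z_{\omega'}|\le K$ when ω and ω′ first differ in place i.

**Corollary 5.** *Given W, K and η > 0, for large n there is no (W,K)-tree of height n and depth at least ηn.*

*Proof.* Suppose such trees exist with n → ∞. Let $\omega^i$ be ω with its i-th digit changed. Define
$$\mu_n=\frac1{n2^m}\sum_\omega\sum_{t=0}^n\delta_{xn_{z_\omega}a_t},\qquad \pi_n=\frac1{n2^m}\sum_\omega\sum_{i=1}^m\delta_{\left(xn_{z_\omega}a_{t_i},\ e^{t_i}(z_{\omega^i}-z_\omega)\right)} .$$
The measure $\pi_n$ has mass at least η and lives on the compact set $W\times\{K^{-1}\le|\zeta|\le K\}$. Its images under (y,ζ) ↦ y and (y,ζ) ↦ $yn_\zeta$ are both at most $\mu_n$.

Take vague limits μ and π. Then μ is a finite $a_1$-invariant measure on $\mathcal X$, π ≠ 0, and both images of π are at most μ. For each ω, at most l of the times $t_i$ exceed n−l, and the others give $|\operatorname{Im}\zeta|\le2e^{-l}$. So ζ is real π-almost surely. Thus the normalization of μ is U-recurrent, contrary to Proposition 4. ∎

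**Corollary 6.** *Let $W\subset\mathcal X$ be compact and β > 0. The following holds for large n. Let x be a frame and $F\subset\{|\operatorname{Re}z|\le1,\ |\operatorname{Im}z|\le e^{-n}\}$. If $xn_za_{-\log|z-z'|}\in W$ for all distinct z, z′ ∈ F, then $\mathcal N(F,e^{-n})\le e^{\beta n}$.*

*Proof.* Splitting F and translating, assume the real parts lie in [0,1). Fix a large integer b and put h = ⌊n/log b⌋. Choose one point of F over each occupied b-adic interval of level h.

Losing a factor $2^h$, keep only the points whose h digits have a given sequence of parities. Two remaining points with exactly k initial digits in common are at distance comparable to $b^{-k}$. These points are the leaves of a rooted tree of height h in which each vertex has at most b children.

Define the rank of a vertex as the largest depth of a subdivided complete binary tree below it. A vertex has at most one child of its own rank. So if the root has rank m, there are at most $\sum_{i\le m}\binom hib^i$ leaves.

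A binary subtree gives a tree in the sense above, with times ⌊k log b⌋ and with compact set and constant depending only on W and b. Hence m = o(n) by Corollary 5, and $\mathcal N(F,e^{-n})\le2^he^{o(n)}$. Choose b with log 2/log b < β. ∎

By Lemma 2(a) and Corollary 6:

> **(2)** In an admissible chart of any C ∈ X, every bounded subset of ℝ∩Λ has box dimension zero.

**Proof of Theorem B.** If C is not dense and $\Gamma^C$ is elementary, apply (2) with $X_0=\overline{\Gamma C}$. ∎

## 4. Cusp excursions halve the entropy

In a horoball of Euclidean diameter d based at p ∈ ℂ, the point (ξ,y) has signed depth $\log\big(dy/(|\xi-p|^2+y^2)\big)$. This gives the following estimate.

> **(H)** Suppose $(\xi,e^{-t})$ has depth at most log A in $h_p$, and $e^L\ge2A$. If $(\xi,e^{-t-L})$ and $(\xi,e^{-s})$ lie in $h_p$, then p ≠ ∞ and $|\xi-p|^2\le2Ae^{-t-s}$.

Indeed, descending a distance L lowers the depth in $h_\infty$ by L, so p ≠ ∞. With $y=e^{-t}$ we have $dy\le A(|\xi-p|^2+y^2)$ and $|\xi-p|^2\le de^{-L}y$. Hence d ≤ 2Ay. Finally $|\xi-p|^2\le de^{-s}$.

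Suppose ξ and ∞ lie in Λ. Call an integer t *thick for ξ* if $(\xi,e^{-t})$ lies in no horoball. Frames based at such points lie in a fixed compact set. Consecutive non-thick times belong to the same horoball.

**Proposition 7.** *Fix a compact $W_0\subset\Gamma\backslash G$ and numbers A₀ ≥ 1, α ≥ β ≥ 0 and ε > 0. There is A₁ such that the following holds for all n ≥ 0.*

*Work in a chart x ∈ W₀ with ∞ ∈ Λ. Let E be a subset of the closed unit ball, each point z of which lies on a line $\ell_z\in X$ of slope at most $e^{-n}$ in absolute value. Suppose that*
$$\mathcal N(E\cap D,e^{-j})\le A_0e^{\alpha(j-i)},\qquad \mathcal N(E\cap D\cap S,e^{-j})\le A_0e^{\beta(j-i)}\tag{3}$$
*for all integers 0 ≤ i ≤ j ≤ n, all balls D of radius $e^{-i}$, and all horizontal strips S of width $e^{-j}$. Then*
$$\mathcal N(E,e^{-n})\le A_1e^{((\alpha+\beta)/2+\varepsilon)n}.$$

*Proof.* We may assume n is large. Let η > 0 be small. Implied constants do not depend on η or n.

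Take K from Lemma 1(d), for a compact set containing all frames of $\mathcal X$ based at thick points or at points (z,1) with |z| ≤ 1 in a chart of W₀. Fix an integer L with $e^L\ge8K^2$, large enough for (H) at all points within hyperbolic distance K of these base points.

**Each line has a path with few thick steps.** Fix z ∈ E. Put t₀ = 0. Choose a crossing point ξ₀ of $\ell_z$ within K of z, on a disc B₀ of diameter at least 1/K.

Given $(\xi_j,B_j,t_j)$, let $t_{j+1}$ be the first time at least $t_j+L$ that is thick for $\xi_j$. If there is none, put $t_{j+1}=\infty$ and stop. Otherwise there are two continuations.

- *Stay:* keep $\xi_j$ and $B_j$.
- *Switch:* by Lemma 1(d), take a crossing point $\xi_{j+1}$ of $\ell_z$ with $K^{-1}\le e^{t_{j+1}}|\xi_{j+1}-\xi_j|\le K$, on a disc $B_{j+1}$ of diameter at least $e^{-t_{j+1}}/K$.

All moves after step i total at most $2Ke^{-t_i-L}\le e^{-t_i}/(4K)$.

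Put m = ⌈ηn⌉. If every sequence of choices had $t_m\le n$, the points $\xi_m$ would form a (W,2K)-tree of depth m and height n. Here we move the chart isometrically so that $\ell_z=\mathbb R$, and W is a fixed compact set. By Corollary 5 this is impossible.

So some path has exactly k ≤ ηn steps $t_1<\dots<t_k\le n$. Choose such a path for each z, and reset $t_{k+1}=n$.

**Counting.** Fix the times $t_1,\dots,t_k$. To *locate z at time t* means to specify a square of the $e^{-t}$-grid containing z.

Every $\xi_j$ is within 2K of z on $\ell_z$, so $\operatorname{Im}\xi_j=\operatorname{Im}z+O(e^{-n})$. At $\xi_j$, the circle $\partial B_j$ makes an angle at least θ₀/2 with the horizontal. Hence $B_j$ and the location of z at a time t ≤ n confine $\xi_j$ to two sets of diameter $O(e^{-t})$.

There are O(1) choices for B₀ and the location at time 0. Suppose $B_j$ and the location at time $t_j$ are known. If $t_{j+1}-t_j\le L$, there are O(1) locations at time $t_{j+1}$.

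Otherwise the points $(\xi_j,e^{-t})$ with $t_j+L\le t\le t_{j+1}-1$ lie in one horoball $h_p$. The first of these points is confined to two sets of bounded hyperbolic diameter, so there are O(1) choices for p. Put $u=\lfloor(t_j+t_{j+1})/2\rfloor$. By (H),
$$\operatorname{Im}z=\operatorname{Im}p+O(e^{-u}).$$
Use the second bound of (3) from $t_j$ to u, and the first from u to $t_{j+1}$. The number of locations at time $t_{j+1}$ is
$$O\big(e^{(\alpha+\beta)(t_{j+1}-t_j)/2}\big).$$
Given this location, there are O(1) choices for $B_{j+1}$, because the discs are disjoint.

Summing over the choices of times gives
$$\mathcal N(E,e^{-n})\le\sum_{k\le\eta n}\binom nk\,O(1)^{k+1}\,e^{(\alpha+\beta)n/2}.$$
For small η this is the required bound. ∎

A *bounded point* of C ∈ X is a point ξ ∈ C such that a geodesic ray to ξ is bounded in M.

**Corollary 8.** *The bounded points of all circles in X lie in an increasing countable union of sets of upper box dimension zero.*

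*Proof.* Let $Z\subset\mathcal X$ be compact with $Za_1=Z$. For x ∈ Z put $E_x=\{z:xn_z\in Z\}$. Then $E_{xn_za_i}=e^i(E_x-z)$ for $z\in E_x$ and i ∈ ℤ. Define
$$h=\limsup_{n\to\infty}\frac1n\log\sup_{x\in Z}\mathcal N\big(E_x\cap\{|z|\le1\},e^{-n}\big)\le2 .$$

By rescaling, the first bound of (3) holds with α = h+ε. By Corollary 6, the second holds with β = ε. Also ∞ ∈ Λ in each chart of Z, and the horizontal lines through $E_x$ lie in X. Proposition 7 gives h ≤ h/2+2ε for every ε > 0. So h = 0.

By (E2), every compactly supported ergodic measure on $\mathcal X$ has zero entropy. For compact $W\subset\mathcal X$, the variational principle then shows that $a_1$ has zero topological entropy on
$$Z^+=\{x:xa_t\in W\text{ for all }t\ge0\}.$$

Let $\mathcal K\subset G$ be compact. Suppose g, g′ ∈ $\mathcal K$ are close, project to $Z^+$, and have orbits that stay close up to time n. Then g(0) and g′(0) are within spherical distance $O(e^{-n})$. So $\{g(0):g\in\mathcal K,\ \Gamma g\in Z^+\}$ has box dimension zero. Now let W and $\mathcal K$ exhaust $\mathcal X$ and G. ∎

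**Corollary 9.** *Fix a chart with ∞ ∈ Λ, and a disc B. Any bounded set F of points at which lines of X cross ∂B has upper box dimension at most 1/2.*

*Proof.* Fix ε > 0 and a large n. Splitting F into finitely many parts and rotating, we may assume the lines have slope at most $e^{-n}$ in absolute value. Then F lies on two uniformly Lipschitz graphs over the imaginary axis. So (3) holds at all scales with α = 1 and β = 0.

Count time 0 as thick. If t is thick for ξ ∈ F and t ≤ t′ ≤ t+n, Proposition 7 gives
$$\mathcal N\big(F\cap\{|w-\xi|\le e^{-t}\},e^{-t'}\big)\le A_1e^{(1/2+\varepsilon)(t'-t)},\tag{4}$$
with A₁ independent of n.

Given a large T and ξ ∈ F, cut [0,T] into blocks as follows. From a thick time t < T, let t′ be the last thick time at most min(t+n,T). Let t″ be the next thick time after t′, or T if that comes first. The next block starts at t″. There are at most T/n+1 blocks.

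Fix all these times and locate ξ successively. From t to t′ use (4). From t′ to t″ the ray is in one horoball. By (H), ξ is within $O(e^{-(t'+t'')/2})$ of one of O(1) known points. Since ξ ∈ ∂B, this leaves $O(e^{(t''-t')/2})$ locations at time t″.

For large n, the constants and the choices of times contribute $O(e^{\varepsilon T})$ in total. So $\mathcal N(F,e^{-T})=O(e^{(1/2+2\varepsilon)T})$. ∎

## 5. Angles and bounded points

Let $\Theta_\infty$ be the set of angles of arcs, of circles in X, that have a tangency point as an endpoint. We use the following theorem of Raz and Zahl [RZ, Thm. 1.11 with α = 1].

> There is c > 0 with the following property. Let φ₁, φ₂, φ₃ be smooth functions on a planar domain, with pairwise independent gradients and nowhere vanishing Blaschke curvature. Fix a compact subset, and let δ be small. Let $\mathcal A$ be a union of δ-squares in that subset. Suppose $\mathcal A$ has area at least $\delta^{1+c}$, and meets each ball of diameter r ≥ δ in area at most $r\delta^{1-c}$. Then some $\varphi_i(\mathcal A)$ has length at least $\delta^{1/2-c}$.

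When φ₁ = u and φ₂ = v, the curvature is a non-zero multiple of $\partial_u\partial_v\log(\partial_u\varphi_3/\partial_v\varphi_3)$.

**Proposition 10.** *$\Theta_\infty$ contains no interval.*

*Proof.* Put a tangency point at ∞, with discs Im w < 0 and Im w > 1. Let S be the closed set of (u,v) ∈ ℝ² for which the line through u and v+i lies in X. There are finitely many cusps, so it suffices to show that the image of S under v−u is meagre.

Each line in S crosses a third disc B. On the connected open set of lines crossing B, let p+iq be the upper crossing point, and let φ₃ be a local coordinate for it on ∂B. Put φ₁ = u and φ₂ = v. From p = (1−q)u+qv we get
$$\partial_u\varphi_3/\partial_v\varphi_3=(1-q)/q .$$

The curvature does not vanish identically. Indeed, let B have radius ρ and centre at height q₀ ∈ (0,1). Near its left vertical tangent line, solving the quadratic equation for q gives $q=f+\sqrt\Delta$ with f and Δ analytic. At that line,
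$$\Delta=0,\qquad\Delta_u=2\rho(1-q_0),\qquad\Delta_v=2\rho q_0 .$$
So $\partial_u\partial_v\log((1-q)/q)$ grows like $\Delta^{-3/2}$ there. The conditions of Raz and Zahl on the $\varphi_i$ therefore hold off a proper analytic subset.

Thus S is a countable union of compact sets S′ of three kinds:

1. single points;
2. subsets of regular analytic curves on which v−u is constant or strictly monotone;
3. subsets of domains where the theorem applies.

By Baire's theorem, it suffices to show that the image of no S′ contains an interval. For the second kind, such an interval would put a regular curve inside X, contrary to Lemma 1(c).

For the third kind, pick one point of S′ over each point of a 10δ-spaced grid in the interval. Let $\mathcal A$ be the union of the δ-squares containing them. Its area is comparable to δ, and it meets each ball of diameter r ≥ δ in area O(rδ). So some $\varphi_i(S')$ has upper box dimension greater than 1/2. This contradicts Corollary 9. ∎

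Given θ ∉ $\Theta_\infty$, call an arc *low* if its angle is at most θ, and *high* otherwise.

**Lemma 11.** *For each R, the frames of $\mathcal X$ based within distance R of both $\sigma_I$ and $\sigma_{I'}$, for some low arc I and high arc I′ of their circle, form a relatively compact set. Moreover, $d(\sigma_I,\sigma_{I'})$ is bounded away from 0 over all low and high arcs of a common circle in X.*

*Proof.* Suppose the base points go arbitrarily deep into horoballs. Then the two discs are tangent at the base of the horoball, which we move to ∞. The circles are lines or have radii tending to infinity. Translate a crossing point into a bounded set and take a limit. We obtain a line of X that makes equal angles with the two half-plane discs. This angle is a limit of both low and high angles, so it equals θ. Then θ ∈ $\Theta_\infty$, a contradiction.

Now suppose the distances tend to 0. By the first part we may translate so that the circles converge and the two discs are fixed. The limit circle crosses both discs at a common point. Again θ ∈ $\Theta_\infty$. ∎

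A *gap* between two arcs I, I′ of C is a component of C∖(I∪I′). Gaps are closed. The following bisection is modelled on the construction of Cantor sets in [MMO2].

**Proposition 12.** *Each gap between two arcs of C ∈ X with different angles contains a bounded point.*

*Proof.* By Proposition 10, choose θ ∉ $\Theta_\infty$ strictly between the two angles.

First suppose that the gap J₀ contains no parabolic fixed point of $\Gamma^C$. Take an admissible chart x with J₀ ⊂ ℝ. We construct nested gaps $J_k$, each bordered by a low arc and a high arc of length at least $c|J_k|$. Here c comes from Lemma 2(b), decreased if necessary so that this holds for k = 0.

Choose an arc in $J_k$ of length at least $c|J_k|$. It is low or high, so one of the two remaining parts of $J_k$ lies between a low and a high arc. Call that part $J_{k+1}$. By the second assertion of Lemma 11, there is c′ > 0 with
$$c'|J_k|\le|J_{k+1}|\le(1-c)|J_k| .$$

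Let ξ be the common point of the $J_k$. The points $(\xi,|J_k|)$ lie within a bounded distance of a low and a high geodesic. By Lemma 11 they are bounded in M. They occur at bounded intervals along the ray to ξ, so ξ is a bounded point.

Finally, suppose J₀ contains a parabolic fixed point of $\Gamma^C$. The set C∩Λ accumulates there from both sides, so it is an interior point of J₀. Take a bounded point in the other gap, and move it into J₀ by a power of the parabolic element. ∎

**Proof of Theorem A.** A wild circle has three arcs with pairwise different angles. By Proposition 12 it has three distinct bounded points. A circle is a locally Lipschitz function of three distinct points on it. By Corollary 8, the wild circles therefore lie in a countable union of sets of upper box dimension zero. The other separating circles of $X_0$ are countable, by Lemmas 1(a) and 3.

Apply this to $X_0=\mathcal C\setminus\Gamma O$, where O runs over the members of a countable base of $\mathcal C$ that meet $\mathcal C_\Lambda$. Every non-dense separating circle lies in one of these sets. This proves the first assertion.

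The closure of the plane of C in M is the union of the planes of $\overline{\Gamma C}$. If C is dense, this is M. Otherwise $\overline{\Gamma C}$ consists of non-dense separating circles by Lemma 1(a), so the union has Hausdorff dimension 2. ∎

## 6. Proof of Theorem C

Assume X contains no ideal polygon. By Lemmas 1(a) and 3, it suffices to show that X has no wild circle. Suppose it has one.

**Step 1: moving away from a tame circle.** Let C be wild and let $C_k\in\Gamma C$ converge to a tame circle E. The set E∩Λ is infinite, so $\Gamma^E$ is non-trivial by Lemma 3. By (P4) it has no parabolic element. So in some chart $E=\hat{\mathbb R}$, and $\Gamma^E$ contains γ(w) = λw with λ > 1.

Let $\mathcal F_E$ be the compact family of circles with polynomial s or sr², where 1 ≤ |s| ≤ λ. Their γ-orbits accumulate on E. By Lemma 3, those that lie in X are wild. We claim that a subsequence of $\gamma^{j_k}C_k$ converges to a circle of $\mathcal F_E$, for suitable integers $j_k$.

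Only finitely many circles of ΓC are γ-invariant. Indeed, their stabilizers are elementary, so an element of Γ taking one to another preserves {0,∞}. The stabilizer of {0,∞} contains ⟨γ⟩ with finite index.

Hence for large k the polynomial of $C_k$ has (q₂,q₀) ≠ (0,0). The map γ sends (q₂,q₁,q₀) to (q₂/λ, q₁, λq₀). The claim follows.

**Step 2: a minimal set.** Consider a chain of orbit closures of wild circles. As in Lemma 1(a), every orbit in X meets a fixed compact subset of $\mathcal C$. So the chain has non-empty intersection.

If the intersection contains a tame circle E, then every member of the chain meets $\mathcal F_E$, and so does the intersection. In all cases, then, it contains a wild circle. By Zorn's lemma there is an orbit closure $X_*\subset X$ of a wild circle in which every wild circle has dense orbit.

**Step 3: wild blow-ups.** Let $C\in X_*$ be wild and let ξ ∈ C be conical. Fix o ∈ ℍ³. A *blow-up at ξ* is a limit of circles $\gamma_kC$ with $\gamma_k\in\Gamma$ and $\gamma_k^{-1}o\to\xi$. Blow-ups exist because ξ is conical. We claim that some blow-up is wild.

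Suppose they are all tame. Take one, $E=\lim\gamma_kC$, with $\gamma_ko\to\eta\in S^2$. Then $\gamma_k^{-1}\to\xi$ locally uniformly on $\overline{\mathbb H^3}\setminus\{\eta\}$.

If η is not a fixed point of the element γ of Step 1, then $\gamma_k^{-1}\gamma^{-j_k}o\to\xi$. In that case Step 1 gives a wild blow-up. So it is enough to find a blow-up for which η is parabolic.

The circle E passes through infinitely many tangency points, crossing the discs there. Choose three of them other than η. Since $\gamma_kC\ne E$, along a subsequence $\gamma_kC$ misses one of them, say p. Let B be a disc at p. Then $\gamma_kC$ has crossing points $\zeta_k\in\partial B$ with $\zeta_k\to p$ and $\zeta_k\ne p$.

Put p at ∞, and choose translations $\tau_k\in\Gamma$ with $\tau_k\zeta_k$ bounded. A subsequence of $\tau_k\gamma_kC$ converges to a line. Since p ≠ η, we have
$$(\tau_k\gamma_k)^{-1}o\to\xi,\qquad\tau_k\gamma_ko\to p .$$
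This is the required blow-up.

**Step 4: exponential branching.** By Theorem A, the angles of circles in X form a null set. Choose two thresholds outside this set that separate three angles of some wild circle in $X_*$. They divide arcs into three colours, and colours are stable under perturbation within X.

A *tripod* consists of a circle of $X_*$, three arcs of different colours, and a *centre* in its plane within distance R of their three geodesics. It is *strict* if these distances are less than R. Fix R so that a strict tripod exists.

The circle of a tripod is wild. By Lemma 11, the space of tripods is compact modulo Γ. Having a strict tripod is an open invariant condition, so by Step 2 every wild circle of $X_*$ has one.

Take a tripod on C and the gap J between two consecutive arcs I, I′ of it. By Proposition 12, J contains a conical point ξ. By Step 3, C has strict tripods with centres tending to ξ. Their arcs eventually lie in I∪J∪I′. Such a tripod has its middle arc in J, and two of its gaps are disjoint subintervals of J. By openness and compactness, we can choose its centre within a uniform distance R′ of the old centre.

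Start with a gap J ⊂ ℝ in an admissible chart, and iterate. Generation k gives $2^k$ distinct arcs in J whose geodesics pass within R+(k+1)R′ of the first centre. Each has length at least $ce^{-kR'}$ for some fixed c > 0. So J∩Λ has positive upper box dimension. This contradicts (2). ∎
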